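\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ti}{Ti}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\title[Catalan-type series and other $G$-functions]
{A sharp linear independence measure\\
for Catalan-type series and other $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J82, 11J72; Secondary 11J91, 11G55, 41A21}
\keywords{Catalan's constant, inverse tangent integral, polylogarithm,
$G$-function, linear independence measure, Pad\'e approximation,
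product theorem}

\begin{document}

\begin{abstract}
We consider $n$ algebraically independent $G$-functions that solve a linear
differential system. We show that linear forms in $1$ and their values at a
rational point $a/b$ admit the exponent $n+\eps$ whenever $b$ is large and
$0<|a/b|\le\exp(-(\log b)^{1-c})$, where $c=c(n,\eps)>0$. The theorem of the
Chudnovskys gives this exponent when $|a|$ is below a small power of~$b$.
The result applies to polylogarithms and to the series whose values at $1$ are
Catalan's constant and the other values of Dirichlet's beta function; the
point $1$ itself is not reached. The main step is a construction of Pad\'e
approximations in many variables that have no common zero away from $x=0$.
\end{abstract}

\maketitle

\section{Introduction}

Ap\'ery's recursions \cite{Ap} prove that $\zeta(2)$ and $\zeta(3)$ are
irrational, and they also bound how well these numbers can be approximated by
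rationals. Zudilin \cite{Zu} found a recursion of the same kind for Catalan's
constant
\[
G=\beta(2),\qquad \beta(k):=\sum_{l=0}^\infty\frac{(-1)^l}{(2l+1)^k},
\]
but its denominators are too large for either conclusion.

The qualitative question has since been answered. A proof that $G$ is
irrational is given in \cite{OA1}, and the period theorem of \cite{OA3} yields
the algebraic independence of $\beta(2),\beta(4),\dots$ (see \cite{Xi}). These
statements give no bounds for linear forms. The expected bound is the one that
holds for almost all real $\xi_1,\dots,\xi_n$: for each $\eps>0$, the
inequality
\begin{equation}\label{main}
|r_0+r_1\xi_1+\dots+r_n\xi_n|\le H^{-n-\eps},
\qquad H:=\max_{0\le k\le n}|r_k|\ge1,
\end{equation}
has finitely many solutions in integers $r_0,\dots,r_n$. By Dirichlet's
theorem, $n$ cannot be replaced by a smaller number in the exponent.

We are not able to prove this for $G$. We study instead the values at other
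rational points of the series
\[
\Ti_k(x):=\sum_{l=0}^\infty\frac{(-1)^lx^{2l+1}}{(2l+1)^k},
\qquad \Ti_1(x)=\arctan x,\quad \Ti_2(1)=G,\quad \Ti_k(1)=\beta(k).
\]

These series are $G$-functions in the sense of Siegel \cite{Si}. In this paper
a \emph{$G$-function} is a series in $\QQ[[x]]$ that satisfies a linear
differential equation over $\QQ(x)$, and whose first $j$ coefficients and their
common denominator are at most $C^j$ in absolute value, for some $C$ and
all~$j$. For values of $G$-functions at $a/b$, D.\,V.~and G.\,V.~Chudnovsky
\cite{CC}, following Galochkin \cite{Ga}, obtained the exponent $n+\eps$ under
the condition
\[
b^{\eps}\ge C|a|^{(n+1)(n+\eps)}.
\]
Thus the numerator has to be below a power of $b$ that tends to $0$ with
$\eps$. For irrationality alone, Siegel announced results that hold in much
larger neighbourhoods of the origin, of size $\exp(-(\log b)^{1/2+\eps})$, and
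Bombieri \cite{Bo} proved theorems of that type. We obtain the sharp exponent
in a neighbourhood of Siegel's shape, with $1-c$ in place of $1/2+\eps$.

For an integer $n\ge1$ and $0<\eps<1$, put
\begin{equation}\label{consts}
\sigma:=\frac{\eps}{7n(n+1)(n+2)},\qquad
c:=\frac{\sigma^2}{3n\log(8/\sigma)}.
\end{equation}

\begin{theorem}\label{th1}
There is a number $b_0=b_0(n,\eps)$ with the following property. If the
integers $a$ and $b\ge b_0$ satisfy
\begin{equation}\label{range}
0<\Bigl|\frac ab\Bigr|\le\exp\bigl(-(\log b)^{1-c}\bigr),
\end{equation}
then inequality \eqref{main} with $\xi_k=\Ti_k(a/b)$, $k=1,\dots,n$, has
finitely many solutions. The same is true for the polylogarithms
$\xi_k=\Li_k(a/b)$.
\end{theorem}

For each fixed $\delta>0$ and all large $b$, condition \eqref{range} admits
every numerator with $0<|a|\le b^{1-\delta}$. Theorem~\ref{th1} is a special
case of the following statement about systems
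\begin{equation}\label{sys}
q(x)y'=A(x)y+B(x),\qquad
q\in\ZZ[x]\setminus\{0\},\quad A\in\ZZ[x]^{n\times n},\quad B\in\ZZ[x]^n.
\end{equation}

\begin{theorem}\label{th2}
Let $f=(f_1,\dots,f_n)$ be a solution of \eqref{sys} whose components are
$G$-functions, algebraically independent over $\CC(x)$. There is a number
$b_0=b_0(f,\eps)$ such that, for all integers $a$ and $b\ge b_0$ satisfying
\eqref{range}, inequality \eqref{main} with $\xi_k=f_k(a/b)$ has finitely many
solutions.
\end{theorem}

The proof follows Roth \cite{Ro} and Schmidt \cite{Sc} in using many
approximations of very different heights. The idea of combining such
approximations with weighted interpolation along a transcendental curve belongs
to the proof \cite{OA2} that $\pi$ has irrationality exponent~$2$; see
\cite{LJZ} and \cite{Ch} for extensions to logarithms. Lemma~\ref{product}
below is a variant of Faltings' product theorem \cite{Fa}, and the use of
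positivity in Section~3 goes back to the treatment of Dyson's lemma by Esnault
and Viehweg \cite{EV}. The new step is the Proposition of Section~3. No result
from the recent preprints mentioned above is used in the proofs.

Replacing $f$ by $f-f(0)$ changes the solutions of \eqref{main} by a fixed
rational substitution and introduces a constant factor on the right-hand side.
We allow for this factor in Lemma~\ref{transfer}, and assume from now on that
$f(0)=0$. We let $\kappa$ be a bound for the degrees of $q$, $A$ and $B$.

\section{Index along the solutions of a linear system}

Let $\Omega:=\{x\in\CC:q(x)\ne0\}$. We first show that the solutions of
\eqref{sys} with dependent components all lie on one hypersurface.

\begin{lemma}\label{special}
There is a nonzero polynomial $S\in\CC[x,Y_1,\dots,Y_n]$ such that
$S(x,y(x))=0$ for every local solution $y$ of \eqref{sys} in $\Omega$ whose
components are algebraically dependent over $\CC(x)$.
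\end{lemma}

\begin{proof}
By analytic continuation it suffices to consider the affine $n$-space
$\mathcal V$ of solutions at a fixed point of $\Omega$ close to~$0$. Their
components generate a Picard--Vessiot extension $\mathcal K$ of $\CC(x)$, and
its Galois group $\mathcal G$ acts on $\mathcal V$. By the Galois
correspondence \cite[Chapter~1]{PS}, the transcendence degree of $\CC(x,y)$
over $\CC(x)$ is the dimension of the orbit $\mathcal Gy$. Hence $\mathcal Gf$
is Zariski open in $\mathcal V$, and its complement contains all solutions with
dependent components.

Let $\mathfrak a$ be the space of polynomial functions on $\mathcal V$ that
vanish on this complement and have degree at most a fixed number, so large that
$\mathfrak a\ne0$. The $\mathcal K$-valued polynomial functions on $\mathcal V$
form the ring $\mathcal K[Y_1,\dots,Y_n]$, where $Y_k(y)=y_k$, because a
fundamental matrix of the homogeneous system is invertible. The action
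$(gF)(y)=g(F(g^{-1}y))$ of $\mathcal G$ on this ring fixes each $Y_k$ and
preserves the subspace $\mathcal K\mathfrak a$. The reduced echelon basis of
$\mathcal K\mathfrak a$ is therefore fixed by $\mathcal G$ and lies in
$\CC(x)[Y_1,\dots,Y_n]$. Take one of its elements and clear denominators.
\end{proof}

Since $S(x,f(x))\ne0$, we can define $k_0:=1+\ord_{x=0}S(x,f(x))$.

Let $X_i=(X_{i1},\dots,X_{in})$, $i=1,\dots,m$, be blocks of variables, and put
$N:=nm+1$. Fix positive integers $L,d_1,\dots,d_m$ such that
\begin{equation}\label{sep}
L>N^{3N}d_1,\qquad d_i>N^{3N}d_{i+1}\quad(1\le i<m).
\end{equation}
For a multi-index $\mu=(\mu_1,\dots,\mu_m)$ with $\mu_i\in\ZZ_{\ge0}^n$, let
$|\mu_i|$ be the sum of the entries of $\mu_i$, and let
\[
\|\mu\|:=\sum_{i=1}^m\frac{|\mu_i|}{d_i}.
\]
By $\deg_{X_i}$ we mean the total degree in the block $X_i$.

Take a point $z=(x_0,\rho_1,\dots,\rho_m)$ of
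$\mathcal U:=\Omega\times\CC^{nm}$. Let $y(t;\rho)$ be the value at $x_0+t$ of
the solution of \eqref{sys} equal to $\rho$ at $x_0$. Then
$y(t;\rho+u)=y(t;\rho)+\Xi(t)u$ with a matrix $\Xi(t)$ that is the identity at
$t=0$. The formulae
\[
x=x_0+t,\qquad X_i=y(t;\rho_i+u_i)\quad(1\le i\le m)
\]
define the \emph{flat coordinates} $(t,u)$ at $z$. Give the monomial $t^ju^\nu$
the weight $j/L+\|\nu\|$. The \emph{index} $\ind_zP$ of a polynomial
$P(x,X_1,\dots,X_m)$ is the least weight of a monomial in its expansion in flat
coordinates. The index of a product is the sum of the indices.

In flat coordinates the derivation
\[
\nabla:=q\frac{\partial}{\partial x}
+\sum_{i=1}^m\sum_{k=1}^n(AX_i+B)_k\frac{\partial}{\partial X_{ik}}
\]
equals $q\,\partial/\partial t$. For each $i$, the derivations
$\partial/\partial X_{ik}$ and $\partial/\partial u_{ik}$ are related by an
invertible matrix that depends on $t$ only. Let $\mathcal D(\omega)$ be the set
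of operators $\partial_X^\nu\nabla^j$ with $j/L+\|\nu\|\le\omega$. It follows
that
\begin{equation}\label{ind}
\begin{gathered}
\ind_zDP\ge\ind_zP-\omega\quad\text{for } D\in\mathcal D(\omega),\\
\ind_zP>\omega\iff (DP)(z)=0\ \text{ for all } D\in\mathcal D(\omega).
\end{gathered}
\end{equation}
These operators do not increase $\deg_{X_i}$, and $\nabla$ increases $\deg_x$
by at most $\kappa$.

\begin{lemma}\label{product}
Let $P\ne0$ be a polynomial with $\deg_{X_i}P\le d_i$ for all $i$. Let
$\mathcal C\subset\mathcal U$ be an irreducible algebraic curve on which $x$ is
not constant. If $\ind_zP>1$ for all $z\in\mathcal C$, then $S(x,X_i)$ vanishes
on $\mathcal C$ for some $i$.
\end{lemma}

\begin{proof}
By \eqref{ind}, the sets $Z_k:=\{z:\ind_zP>k/N\}$, $k=0,\dots,N$, form a
decreasing chain of proper closed subsets of $\mathcal U$ containing
$\mathcal C$. The largest dimension of a component of $Z_k$ containing
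$\mathcal C$ cannot drop $N$ times. So for some $k<N$ there is a component
$Z\supset\mathcal C$ of $Z_k$ that lies in $Z_{k+1}$. Let $s$ be its
codimension, $1\le s<N$.

Choose $s$ general linear combinations $P_1,\dots,P_s$ of the polynomials $DP$
with $D\in\mathcal D(k/N)$. Then $Z$ is a component of their common zero set,
and \eqref{ind} gives
\begin{equation}\label{jump}
\ind_zP_l>1/N\qquad(z\in Z,\ 1\le l\le s).
\end{equation}
Let $M$ be the length of $\mathcal O_{\mathcal U,Z}/(P_1,\dots,P_s)$. For a
general point $z\in Z$ and every $s$-dimensional manifold $\Sigma$ meeting $Z$
transversally at $z$, we have
\begin{equation}\label{slice}
M=\dim_{\CC}\mathcal O_{\Sigma,z}/(P_1,\dots,P_s).
\end{equation}
Indeed, near $z$ the complete intersection $P_1=\dots=P_s=0$ is Cohen--Macaulay
and is supported on the smooth variety $Z$, and the equations of $\Sigma$
restrict to local coordinates on $Z$; see \cite[Theorems 14.7 and 17.11]{Ma}.

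Call a set of $s$ coordinates $X_{ik}$ \emph{transversal} if the remaining
coordinates, including $x$, form a transcendence basis of $\CC(Z)$. Such sets
exist because $x$ is not constant on $Z$. If a transversal set has $s_i$
elements in the block $X_i$, then
\begin{equation}\label{mult}
N^{-2N}\prod_id_i^{s_i}\le M\le N^N\prod_id_i^{s_i}.
\end{equation}
For the upper bound, let $\Sigma$ be the affine space through $z$ on which the
remaining coordinates are constant. B\'ezout's theorem in $(\PP^1)^s$ bounds the
multiplicity of the isolated zero $z$ by $s!\prod d_i^{s_i}$. For the lower
bound, let $\Sigma$ be the coordinate subspace of the corresponding flat
coordinates $u_{ik}$; it has the same tangent space at~$z$. The monomials in
which each of these $u_{ik}$ has exponent at most $d_i/N^2$ have weight less
than $1/N$. By \eqref{jump} they are linearly independent in the quotient
\eqref{slice}, which gives the lower bound.

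Suppose that $\nabla$ is not tangent to $Z$ at a general point. Then one of the
chosen coordinates $u_{ik}$ can be replaced by $t$ without losing
transversality. The same count gives $M\ge N^{-2N}(L/d_1)\prod d_i^{s_i}$,
contrary to \eqref{sep} and \eqref{mult}. Hence $\nabla$ preserves the ideal
of~$Z$.

Now form a transcendence basis of $\CC(Z)$ by going through the coordinates in
the order $x,X_1,\dots,X_m$ and keeping each one that is independent of those
already kept. Let $s_1,\dots,s_m$ belong to the complementary transversal set,
and choose $i$ with $s_i>0$. We claim that $x,X_{i1},\dots,X_{in}$ are
algebraically dependent on $Z$. Otherwise there is a transversal set with
numbers $s_1',\dots,s_m'$ and $s_i'=0$. By the choice of the first basis, the
integers $\lambda_j:=\sum_{l\le j}(s_l'-s_l)$ are nonnegative. They are not all
zero, and $\lambda_m=0$. Thus
\[
\prod_{l=1}^md_l^{s_l'-s_l}=\prod_{j=1}^{m-1}(d_j/d_{j+1})^{\lambda_j}>N^{3N},
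\]
which contradicts \eqref{mult}.

So some nonzero polynomial $\Psi(x,X_i)$ vanishes on $Z$, and then all
$\nabla^j\Psi$ do. For each point $(x_0,\rho_1,\dots,\rho_m)$ of $Z$, the
solution through $(x_0,\rho_i)$ therefore satisfies $\Psi=0$. By
Lemma~\ref{special}, $S(x_0,\rho_i)=0$.
\end{proof}

Condition \eqref{sep} passes to any nonempty subset of the blocks, and so does
Lemma~\ref{product}.

\section{Pad\'e approximations without common zeros}

Put $\theta:=n/(n+1)-2\sigma$. In addition to \eqref{sep}, let $T$ be a
positive integer and assume that
\begin{equation}\label{TL}
m\ge2/\sigma,\qquad L\ge k_0(d_1+\dots+d_m),\qquad
me^{-2\sigma^2m}\,T\le L\le T.
\end{equation}
For a polynomial $P(x,X_1,\dots,X_m)$ write
\begin{equation}\label{expand}
P(x,f(x)+U_1,\dots,f(x)+U_m)=\sum_\mu P_\mu(x)U^\mu,
\end{equation}
and define
\[
v(P):=\min_\mu\Bigl(\frac{\ord_{x=0}P_\mu}{T}+\|\mu\|\Bigr).
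\]
This is the valuation that gives $x$ the weight $1/T$ and $U_{ik}$ the weight
$1/d_i$. A lower bound for $v(P)$ is a system of Pad\'e conditions at $x=0$.

In the coordinates $(x,U)$ we have
$\nabla=q\,\partial/\partial x+\sum(AU_i)_k\,\partial/\partial U_{ik}$. Since
$L\le T$, it follows that
\begin{equation}\label{vD}
v(DP)\ge v(P)-1\qquad\text{for } D\in\mathcal D(1).
\end{equation}

We shall use the following \emph{truncation principle} several times. If terms
of weight greater than $1/d_i$ are added to the variables of weight $1/d_i$,
the part of lowest weight of a power series does not change. In particular,
$v(P)$ is unchanged if, in the $i$th block of \eqref{expand}, $f$ is replaced by
its Taylor polynomial of any degree at least $\lfloor T/d_i\rfloor$.

\begin{proposition}
Assume \eqref{sep} and \eqref{TL}, and let $z\in\CC\times\CC^{nm}$ have nonzero
first coordinate. Then there are an integer $l\ge1$ and a polynomial
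$Q\in\CC[x,X_1,\dots,X_m]$ such that
\[
\deg_xQ\le(2\kappa+4)lL,\qquad \deg_{X_i}Q\le(1+\sigma)ld_i,\qquad
v(Q)\ge l\theta m,\qquad Q(z)\ne0.
\]
\end{proposition}

A count of unknowns gives a nonzero polynomial with the first three properties.
The Proposition says that the fourth can be added at the cost of a factor in
$\deg_x$ that is independent of~$m$. The large constant $N^{3N}$ of
Lemma~\ref{product} enters only through \eqref{sep}.

\begin{lemma}\label{count}
For each $I\subset\{1,\dots,m\}$ there is a nonzero polynomial $P_I$ in $x$ and
the blocks $X_i$, $i\in I$, such that
\[
\deg_xP_I\le L,\qquad \deg_{X_i}P_I\le d_i,\qquad
v(P_I)\ge\theta m+1-(m-|I|).
\]
\end{lemma}

\begin{proof}
Let $\mu_1,\dots,\mu_m$ be independent, with $\mu_i$ uniformly distributed on
the multi-indices with $|\mu_i|\le d_i$. By the symmetry among
$d_i-|\mu_i|,\mu_{i1},\dots,\mu_{in}$, the variable $|\mu_i|/d_i\in[0,1]$ has
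mean $n/(n+1)$. Since $\theta m+1\le(n/(n+1)-\sigma)m$, Hoeffding's inequality
\cite{Ho} shows that $\|\mu\|<\theta m+1$ with probability at most
$e^{-2\sigma^2m}$. This event contains the event
\[
\sum_{i\in I}|\mu_i|/d_i<\theta m+1-(m-|I|).
\]
Let $R_I$ be the number of all multi-indices $(\mu_i)_{i\in I}$ with
$|\mu_i|\le d_i$. The required bound for $v(P_I)$ amounts to at most
$e^{-2\sigma^2m}R_I\cdot mT\le LR_I$ homogeneous linear equations in $(L+1)R_I$
unknowns. For $I=\varnothing$ there are no equations, and we take $P_I=1$.
\end{proof}

Let $\mathcal X:=\PP^1\times(\PP^n)^m$, with homogeneous coordinates
$(X_{i0}:X_i)$ on the $i$th copy of $\PP^n$, and let
\[
\mathcal L:=\mathcal O\bigl((\kappa+2)L,d_1,\dots,d_m\bigr).
\]
Let $\varphi$ be the Taylor polynomial of $f$ of degree $T$, and put
$V_i:=X_i-\varphi(x)X_{i0}$. Over the chart $x\ne\infty$, the sections
\begin{equation}\label{gen}
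x^j\prod_{i=1}^mX_{i0}^{d_i-|\mu_i|}V_i^{\mu_i},
\qquad |\mu_i|\le d_i,\quad \frac jT+\|\mu\|\ge\theta m,
\end{equation}
generate $\mathcal J\mathcal L$ for an ideal sheaf $\mathcal J$. Those with
$j=mT$ have no common zero outside $x=0$, so we can extend $\mathcal J$ to
$\mathcal X$ by the unit ideal. Let $\pi\colon\mathcal Y\to\mathcal X$ be the
blow-up of $\mathcal J$, and write
$\mathcal J\mathcal O_{\mathcal Y}=\mathcal O(-E)$.

\begin{lemma}\label{nef}
The line bundle $\mathcal N:=\pi^*\mathcal L\otimes\mathcal O(-E)$ is nef, that
is, it has nonnegative degree on every irreducible curve in $\mathcal Y$.
\end{lemma}

\begin{proof}
The sections \eqref{gen} generate $\mathcal N$ over $x\ne\infty$, and
$\mathcal N=\pi^*\mathcal L$ over $x\ne0$. This settles the curves on which $x$
is constant. Any other curve maps birationally onto its image in $\mathcal X$.
Let $\mathcal C$ be its normalization. We have to show that
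\begin{equation}\label{curve}
\sum_{p\in\mathcal C,\ x(p)=0}\ord_p\mathcal J\le\deg_{\mathcal C}\mathcal L
=(\kappa+2)L\deg x+\sum_{i=1}^md_i\deg X_i,
\end{equation}
where $\deg x$ and $\deg X_i$ are the degrees on $\mathcal C$ of the hyperplane
bundles of the factors.

Let $I$ be the set of those $i$ for which neither $X_{i0}$ nor
$S(x,X_i/X_{i0})$ vanishes identically on~$\mathcal C$. If $I\ne\varnothing$,
apply Lemma~\ref{product} to $P_I$ and to the projection of $\mathcal C$ to the
coordinates $x$ and $X_i$, $i\in I$. By \eqref{ind} there is an operator
$D\in\mathcal D(1)$ for which $P:=DP_I$ does not vanish identically on
$\mathcal C$. If $I=\varnothing$, put $P:=1$. In both cases Lemma~\ref{count}
and \eqref{vD} give
\[
\deg_xP\le(\kappa+1)L,\qquad v(P)\ge\theta m-(m-|I|).
\]
Homogenize $P$ to degree $d_i$ in each block $i\in I$. Counting its zeros on
$\mathcal C$, we get
\begin{equation}\label{zeros}
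\sum_{x(p)=0}\ord_pP\le(\kappa+1)L\deg x+\sum_{i\in I}d_i\deg X_i.
\end{equation}

Fix $p$ with $x(p)=0$. By the truncation principle, $P$ is a linear combination
of monomials $x^j\prod_{i\in I}X_{i0}^{d_i-|\mu_i|}V_i^{\mu_i}$ of weight at
least $\theta m-(m-|I|)$. Choose one whose order at $p$ is at most $\ord_pP$.

For each $i\notin I$ there is a $k$ such that
$\ord_pV_{ik}\le k_0\ord_px$. This is clear unless all $V_{ik}$ vanish at $p$.
In that case $X_{i0}(p)\ne0$, and we normalize $X_{i0}=1$. Since $i\notin I$,
we have $S(x,\varphi(x)+V_i)=0$ on $\mathcal C$. Therefore
\[
\min_k\ord_pV_{ik}\le\ord_pS(x,\varphi(x))=(k_0-1)\ord_px,
\]
where the equality holds because $T\ge k_0$.

Multiply the chosen monomial by these $V_{ik}^{d_i}$, one for each
$i\notin I$. The weight increases by $m-|I|$, so the result is one of the
sections \eqref{gen}. By \eqref{TL},
\[
\ord_p\mathcal J\le\ord_pP+L\ord_px.
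\]
Summing over $p$ and using \eqref{zeros}, we obtain \eqref{curve}.
\end{proof}

\begin{proof}[Proof of the Proposition]
Since $\mathcal L$ is ample and $\mathcal O(-E)$ is $\pi$-ample, the bundle
$\pi^*\mathcal L^k\otimes\mathcal O(-E)$ is ample for some $k\ge1$. Fix an
integer $r\ge k/\sigma$. The product of a nef bundle and an ample bundle is
ample \cite[Corollary 1.4.10]{La}. Hence
\[
\mathcal N^{r-1}\otimes\pi^*\mathcal L^k\otimes\mathcal O(-E)
=\pi^*\mathcal L^{r+k-1}\otimes\mathcal O(-rE)
\]
is ample. Let $l$ be a large multiple of $r$, and put
$l':=l(r+k-1)/r\le(1+\sigma)l$. Then
$\pi^*\mathcal L^{l'}\otimes\mathcal O(-lE)$ is generated by global sections,
and $\pi_*\mathcal O(-lE)=\mathcal J^l$ by \cite[Lemma 5.4.24]{La}. As $\pi$ is
an isomorphism near $z$, some global section of $\mathcal J^l\mathcal L^{l'}$
is nonzero at $z$. On the affine chart it is a polynomial $Q$ of the stated
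degrees. It lies in the $l$th power of the ideal generated by the polynomials
\eqref{gen} with $X_{i0}=1$, so $v(Q)\ge l\theta m$.
\end{proof}

\section{Connection with linear forms}

From now on $C$ denotes a positive constant, not always the same, that depends
only on $f$, the system \eqref{sys} and $\eps$. In particular it does not depend
on $a$, $b$ or $m$.

Every solution of \eqref{sys} satisfies
\begin{equation}\label{der}
\frac{y^{(j)}}{j!}=\frac{A_jy+B_j}{q^j}\qquad(j=0,1,2,\dots),
\end{equation}
where $A_j$ and $B_j$ have entries in $\QQ[x]$ of degree at most $\kappa j$.
Let $\delta_j$ be the least common denominator of the coefficients of
$A_l,B_l$ for $l\le j$ and of the Taylor coefficients of $f$ up to degree~$j$.
We have
\begin{equation}\label{gal}
\delta_j\le C^j.
\end{equation}
For the coefficients of $f$ this is part of the definition. For those of
$A_l,B_l$ it is the theorem of the Chudnovskys (\cite{CC}; see
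\cite[Chapter~VIII]{DGS}): a homogeneous system has this property if it has a
solution whose components are $G$-functions linearly independent over $\QQ(x)$.
We apply it to the vector $(1,f_1,\dots,f_n)$.

Put $\alpha:=n+\eps-\eps/n$ and $\gamma:=1+\eps/n$. The next lemma is
Khintchine's transference principle in the form we need.

\begin{lemma}\label{transfer}
Let $K\ge1$, and let $r\in\ZZ^{n+1}$ satisfy
$|r_0+r_1\xi_1+\dots+r_n\xi_n|\le KH^{-n-\eps}$, where $H=\max|r_k|>nK$. Then
there are integers $p_0,\dots,p_n$ with
\[
1\le p_0\le H^\alpha,\qquad |p_0\xi_k-p_k|\le nKH^{-\gamma}\quad(1\le k\le n).
\]
\end{lemma}

\begin{proof}
We may assume that $|r_n|=\max_{k\ge1}|r_k|$; this number is not zero. Since
$\alpha-(n-1)\gamma=1$, Minkowski's theorem on linear forms gives a nonzero
vector $p\in\ZZ^{n+1}$ with
\[
0\le p_0\le|r_n|H^{\alpha-1},\qquad
|p_0\xi_k-p_k|<H^{-\gamma}\ \ (1\le k<n),\qquad
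\Bigl|\sum_{k=0}^nr_kp_k\Bigr|<1.
\]
The last sum is an integer, hence zero, and so
\[
\sum_{k=1}^nr_k(p_0\xi_k-p_k)=p_0(r_0+r_1\xi_1+\dots+r_n\xi_n).
\]
As $\alpha-1-n-\eps=-\gamma$, this gives $|p_0\xi_n-p_n|\le nKH^{-\gamma}<1$.
Finally, $p_0=0$ would force $p=0$.
\end{proof}

Let $x_0=a/b$ satisfy \eqref{range} with $b$ sufficiently large, and suppose
that Theorem~\ref{th2} fails at $x_0$. Put
\[
h:=\log b,\qquad g:=h^{1-c},\qquad m:=\lceil c\sigma^{-2}\log h\rceil.
\]
Thus $|x_0|\le e^{-g}$, $q(x_0)\ne0$, and $m\to\infty$ as $b\to\infty$.

Lemma~\ref{transfer} applies with arbitrarily large $H$. We choose $H_1$ large
in terms of $b$, and then $H_2,\dots,H_m$ with
$\log H_{i+1}>2N^{3N}\log H_i$. We get integers $q_i$ and vectors
$\rho_i\in q_i^{-1}\ZZ^n$ such that
\begin{equation}\label{approx}
1\le q_i\le H_i^\alpha,\qquad
|\rho_i-f(x_0)|\le C\eta_i,\qquad \eta_i:=H_i^{-\gamma}/q_i.
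\end{equation}
Put $z:=(x_0,\rho_1,\dots,\rho_m)$.

For large $W$ there are positive integers $d_i$, $L$, $T$ with
\begin{equation}\label{param}
\begin{gathered}
(1-\sigma)W\le d_i\log H_i\le W,\\
\frac W{2mh}\le L\le\frac W{mh},\qquad
\frac{2(n+2)W}g\le T\le\frac{3(n+2)W}g.
\end{gathered}
\end{equation}
The choice of the $H_i$ gives \eqref{sep} and the second condition in
\eqref{TL}. The third holds for large $b$, because
$e^{-2\sigma^2m}\le h^{-2c}$ and $1\le T/L\le Cmh^c$. So the Proposition
applies at $z$.

Multiplying $W$, $d_i$, $L$ and $T$ by $l$ preserves \eqref{sep}, \eqref{TL}
and \eqref{param}, and divides $v$ by $l$. We may therefore assume that the
polynomial $Q$ of the Proposition has $l=1$.

Let $\mathcal P$ be the space of complex polynomials with
\[
\deg_xP\le(2\kappa+5)L,\qquad
\deg_{X_i}P\le d_i^*:=\lfloor(1+2\sigma)d_i\rfloor.
\]
Its dimension $R$ is at most $e^{CL}$, since $\sum d_i\le L$. Put
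\[
\mathcal A:=\{P\in\mathcal P:v(P)\ge\theta m\},\qquad
\mathcal A_0:=\{P\in\mathcal A:\ind_zP>\sigma m\}.
\]
We shall estimate $\dim(\mathcal A/\mathcal A_0)$ from both sides. We write
$|P|$ for the largest absolute value of a coefficient of $P$.

\begin{lemma}\label{vanish}
If $P\in\mathcal A$ has integer coefficients and $|P|\le e^W$, then
$P\in\mathcal A_0$.
\end{lemma}

\begin{proof}
Suppose not. Let $F(t,u)$ be the expansion of $P$ in flat coordinates at $z$,
and let $F_{j\nu}t^ju^\nu$ be a nonzero term of least weight. Then
$\|\nu\|\le\sigma m$ and $j\le mL\le W/h$.

We first find a denominator for $F_{j\nu}$. Replace $y(t;\rho_i+u_i)$ by its
Taylor polynomial in $t$ of degree $L_i:=\lfloor L/d_i\rfloor$. This amounts to
adding multiples of $t^{L_i+1}$ to $u_i$, so by the truncation principle it
does not change $F_{j\nu}$. The number $\Delta:=|b^\kappa q(x_0)|$ is an
integer with $1\le\Delta\le Cb^\kappa$. Substitute $\Delta t$ for $t$. By
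\eqref{der}, the $i$th Taylor polynomial then has integer coefficients after
multiplication by $\delta_{L_i}q_i$. Hence
\[
b^{(2\kappa+5)L}\Delta^j\prod_i(\delta_{L_i}q_i)^{d_i^*}\cdot F_{j\nu}\in\ZZ.
\]
By \eqref{gal} and \eqref{param}, this gives
\begin{equation}\label{lower}
|F_{j\nu}|\prod_iq_i^{d_i^*}\ge e^{-CW}.
\end{equation}

Next we estimate $F$ on the polydisc $|t|\le b^{-\kappa-2}$,
$|u_{ik}|\le\eta_i$. For $x=x_0+t$ we have $|q(x)|\ge b^{-\kappa}/2$ and
$|x|\le2e^{-g}$. Gronwall's inequality shows that $\Xi(t)$ is bounded by $C$.
So, by \eqref{approx}, the vectors $U_i:=y(t;\rho_i+u_i)-f(x)$ satisfy
$|U_i|\le C\eta_i$. We have $F=\sum_\mu P_\mu(x)U^\mu$ as in \eqref{expand}.

On a fixed disc around $0$ on which $|f|\le1$, each $P_\mu$ is bounded by
$e^{CW}$. It vanishes at $0$ to order at least $T(\theta m-\|\mu\|)^+$, where
$w^+=\max(w,0)$. Schwarz's lemma and \eqref{param} give
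\[
|P_\mu(x)|\le e^{CW}\exp\bigl(-\tfrac12gT(\theta m-\|\mu\|)^+\bigr)
\le e^{CW}\exp\bigl(-(n+2)W(\theta m-\|\mu\|)^+\bigr).
\]
Since $|\mu_i|\le d_i^*$, we also have
\[
\prod_iq_i^{d_i^*}\eta_i^{|\mu_i|}
\le\prod_iH_i^{\alpha d_i^*-(\alpha+\gamma)|\mu_i|}
\le\exp\bigl(\alpha(1+2\sigma)mW-(\alpha+\gamma)(1-\sigma)\|\mu\|W\bigr).
\]
Multiply these two bounds and use $\alpha+\gamma=n+1+\eps\le n+2$. There are at
most $R\le e^{CW}$ multi-indices $\mu$, and
$C^{|\mu_1|+\dots+|\mu_m|}\le e^{CW}$. So on the polydisc
\[
|F|\prod_iq_i^{d_i^*}\le
\exp\bigl(CW+\alpha(1+2\sigma)mW-(\alpha+\gamma)(1-\sigma)\theta mW\bigr).
\]
Cauchy's inequality for $F_{j\nu}$ introduces the factor
\[
b^{(\kappa+2)j}\prod_i\eta_i^{-|\nu_i|}
\le\exp\bigl(CW+(\alpha+\gamma)\sigma mW\bigr).
\]
The total coefficient of $mW$ in the exponent is
\begin{align*}
\alpha(1+2\sigma)-(\alpha+\gamma)\bigl((1-\sigma)\theta-\sigma\bigr)
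&\le\frac{\alpha-n\gamma}{n+1}+6(n+2)\sigma\\
&=-\frac{\eps}{n(n+1)}+6(n+2)\sigma=-(n+2)\sigma,
\end{align*}
by \eqref{consts}. Thus the left-hand side of \eqref{lower} is at most
$e^{(C-\sigma m)W}$. This contradicts \eqref{lower} when $b$, and with it $m$,
is large.
\end{proof}

\begin{lemma}\label{upper}
We have $\dim(\mathcal A/\mathcal A_0)\le CmR/g$.
\end{lemma}

\begin{proof}
In the $i$th block of \eqref{expand}, replace $f$ by its Taylor polynomial of
degree $T_i:=\lfloor T/d_i\rfloor$. By the truncation principle, $\mathcal A$
is defined by the vanishing of the coefficients of $x^jU^\mu$ with
$j/T+\|\mu\|<\theta m$. After multiplication by
$\prod_i\delta_{T_i}^{d_i^*}$, these are linear equations in the coefficients
of $P$ with integer coefficients of absolute value at most
\[
\prod_iC^{T_id_i^*}\le e^{CmT}.
\]
Keep a maximal independent set of these equations, with matrix $\mathsf M$. By
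the theorem of Bombieri and Vaaler \cite[Theorem~2]{BV}, $\mathcal A$ has a
basis of integer polynomials $P_k$ with
\[
\prod_k|P_k|\le\sqrt{\det(\mathsf M\mathsf M^{\mathsf T})}
\le\bigl(\sqrt R\,e^{CmT}\bigr)^R\le e^{CmTR}.
\]
As every $|P_k|\ge1$, at most $CmTR/W\le CmR/g$ of them satisfy $|P_k|>e^W$.
The others lie in $\mathcal A_0$ by Lemma~\ref{vanish}.
\end{proof}

\begin{lemma}\label{rank}
We have $\dim(\mathcal A/\mathcal A_0)\ge(\sigma/8)^{nm}R/(2\kappa+5)$.
\end{lemma}

\begin{proof}
Let $\Phi\ne0$ be a polynomial with $\deg_x\Phi\le L$ and
$\deg_{X_i}\Phi\le\sigma d_i/2$. Then $Q\Phi\in\mathcal A$.

Split $\Phi$ into parts that are homogeneous in each block. Let $\Phi^*$ be a
nonzero part of largest total degree in $X$, say of degrees $k_1,\dots,k_m$.
In flat coordinates at $z$, the part of $\Phi$ of these degrees in
$u_1,\dots,u_m$ is
\[
\Phi^*\bigl(x_0+t,\Xi(t)u_1,\dots,\Xi(t)u_m\bigr).
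\]
Its order in $t$ is at most $L$, because $\Xi(0)$ is the identity. Since
$Q(z)\ne0$, we conclude that
\[
\ind_z(Q\Phi)=\ind_z\Phi\le1+\sum_ik_i/d_i\le1+\sigma m/2\le\sigma m.
\]
So multiplication by $Q$ embeds the space of these $\Phi$ into
$\mathcal A/\mathcal A_0$. The ratio of its dimension to $R$ is
\[
\frac{L+1}{(2\kappa+5)L+1}\prod_{i=1}^m\prod_{k=1}^n
\frac{\lfloor\sigma d_i/2\rfloor+k}{d_i^*+k}
\ge\frac{(\sigma/8)^{nm}}{2\kappa+5}.\qedhere
\]
\end{proof}

Lemmas \ref{upper} and \ref{rank} give
\begin{equation}\label{final}
g\le Cm(8/\sigma)^{nm}.
\end{equation}
By the definitions of $m$ and $c$, the right-hand side is at most
$Ch^{1/3}\log h$, whereas $g=h^{1-c}\ge h^{2/3}$. This is impossible for large
$b$, and Theorem~\ref{th2} is proved.

\begin{proof}[Proof of Theorem \ref{th1}]
The series $\Ti_k$ are $G$-functions. The equations
\[
(1+x^2)\Ti_1'=1,\qquad x\Ti_k'=\Ti_{k-1}\quad(2\le k\le n)
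\]
give a system of the form \eqref{sys} with $q=x(1+x^2)$. It remains to check
algebraic independence.

Work near a small nonzero point, and write $\mathrm i=\sqrt{-1}$. For a
suitable branch $\lambda=\log(x/\mathrm i)$, continuation along a loop around
$\mathrm i$ fixes $\lambda$ and adds $\pm\pi\lambda^{k-1}/(k-1)!$ to $\Ti_k$,
with a sign independent of~$k$. A small loop around $0$ fixes every $\Ti_k$ and
adds $2\pi\mathrm i$ to $\lambda$. Conjugates of the first loop by powers of
the second therefore fix $\lambda$ and add to $(\Ti_1,\dots,\Ti_n)$ the vectors
\[
\pm\pi\biggl(\frac{(\lambda+2\pi\mathrm il)^{k-1}}{(k-1)!}\biggr)_{1\le k\le n},
\qquad l=0,\dots,n-1.
\]
By Vandermonde's formula these vectors form a basis of $\CC^n$ for each $x$. A
polynomial relation among $x,\Ti_1,\dots,\Ti_n$ remains true when any integer
combination of them is added. Such combinations are Zariski dense in $\CC^n$,
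so the relation is trivial.

For $\Li_1,\dots,\Li_n$ the argument is the same, with the point $1$ in place
of $\mathrm i$ and the factor $2\pi\mathrm i$ in place of $\pi$.
\end{proof}

\section{Concluding remarks}

Algebraic independence in Theorem~\ref{th2} cannot be weakened to the linear
independence assumed in \cite{CC}. The $G$-function $\sqrt{1+x}$ takes rational
values at the points $x=(2u+1)/u^2$, and these satisfy \eqref{range} for all
large integers~$u$.

As in Roth's theorem, the proof gives no bound for the largest solution of
\eqref{main}. Setting $r_1=\dots=r_{n-1}=0$ shows that $\Ti_n(a/b)$ and
$\Li_n(a/b)$ have irrationality exponent at most $n+1+\eps$ under the
hypotheses of Theorem~\ref{th1}. For $n\ge2$ this is larger than the expected
value~$2$. The exponent is sharp for the full linear form, and we make no such
claim for a single value.

Finally, the distance to Catalan's constant can be read from \eqref{final}. Its
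left-hand side is the analytic gain from the smallness of the point. Its
right-hand side comes from the denominators \eqref{gal} and from the proportion
of Pad\'e approximations counted in Lemma~\ref{rank}. At $x=1$ there is no gain
to set against it, and the question whether $G$ has irrationality exponent $2$
is left open.

\begin{thebibliography}{DGS}

\bibitem[Ap]{Ap} R.~Ap\'ery,
\emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$},
Ast\'erisque \textbf{61} (1979), 11--13.

\bibitem[Bo]{Bo} E.~Bombieri,
\emph{On $G$-functions},
Recent progress in analytic number theory, vol.~2, Academic Press, London, 1981,
1--67.

\bibitem[BV]{BV} E.~Bombieri and J.~Vaaler,
\emph{On Siegel's lemma},
Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[CC]{CC} D.\,V.~Chudnovsky and G.\,V.~Chudnovsky,
\emph{Applications of Pad\'e approximations to diophantine inequalities in
values of $G$-functions},
Lecture Notes in Math. \textbf{1135}, Springer, Berlin, 1985, 9--51.

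\bibitem[Ch]{Ch} G.\,V.~Chudnovsky,
\emph{Irrationality exponents of logarithmic numbers: values, quotients, and
graded approximation}, arXiv:2610.28079 (2026).

\bibitem[DGS]{DGS} B.~Dwork, G.~Gerotto and F.\,J.~Sullivan,
\emph{An introduction to $G$-functions},
Ann. of Math. Stud. \textbf{133}, Princeton Univ. Press, Princeton, 1994.

\bibitem[EV]{EV} H.~Esnault and E.~Viehweg,
\emph{Dyson's lemma for polynomials in several variables (and the theorem of
Roth)}, Invent. Math. \textbf{78} (1984), 445--490.

\bibitem[Fa]{Fa} G.~Faltings,
\emph{Diophantine approximation on abelian varieties},
Ann. of Math. (2) \textbf{133} (1991), 549--576.

\bibitem[Ga]{Ga} A.\,I.~Galochkin,
\emph{Estimates from below of polynomials in the values of analytic functions
of a certain class}, Mat. Sb. \textbf{95} (1974), 396--417.

\bibitem[Ho]{Ho} W.~Hoeffding,
\emph{Probability inequalities for sums of bounded random variables},
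J. Amer. Statist. Assoc. \textbf{58} (1963), 13--30.

\bibitem[La]{La} R.~Lazarsfeld,
\emph{Positivity in algebraic geometry} I, Springer, Berlin, 2004.

\bibitem[LJZ]{LJZ} J.~Liu, K.~Jiang and P.~Zhang,
\emph{Irrationality exponents of logarithms of positive rational numbers},
arXiv:2610.10192 (2026).

\bibitem[Ma]{Ma} H.~Matsumura,
\emph{Commutative ring theory}, Cambridge Univ. Press, Cambridge, 1986.

\bibitem[OA1]{OA1} OpenAI,
\emph{Catalan's constant is irrational}, preprint (24 September 2026).

\bibitem[OA2]{OA2} OpenAI,
\emph{The irrationality exponent of $\pi$ is $2$}, preprint (24 September 2026).

\bibitem[OA3]{OA3} OpenAI,
\emph{Monodromy and algebraic relations among periods},
preprint (December 2026).

\bibitem[PS]{PS} M.~van der Put and M.\,F.~Singer,
\emph{Galois theory of linear differential equations},
Grundlehren Math. Wiss. \textbf{328}, Springer, Berlin, 2003.

\bibitem[Ro]{Ro} K.\,F.~Roth,
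\emph{Rational approximations to algebraic numbers},
Mathematika \textbf{2} (1955), 1--20.

\bibitem[Sc]{Sc} W.\,M.~Schmidt,
\emph{Simultaneous approximation to algebraic numbers by rationals},
Acta Math. \textbf{125} (1970), 189--201.

\bibitem[Si]{Si} C.\,L.~Siegel,
\emph{\"Uber einige Anwendungen diophantischer Approximationen},
Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no.~1.

\bibitem[Xi]{Xi} L.~Xiang,
\emph{Joint algebraic independence of Gamma values, prime logarithms, odd zeta
and even beta values}, arXiv:2612.21001 (2026).

\bibitem[Zu]{Zu} W.~Zudilin,
\emph{An Ap\'ery-like difference equation for Catalan's constant},
arXiv:math/0201024 (2002).

\end{thebibliography}
\end{document}
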